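\documentclass[a4paper,12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\pd}{\partial}
\newcommand{\Lie}{\mathrm{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
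\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{The Cauchy problem for spacetimes with a distributional thin shell source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the initial value problem for the Einstein equations whose source is a delta distribution on a freely moving timelike hypersurface. For closed domain walls, and for closed barotropic fluid shells under tension, we prove local existence, geometric uniqueness and continuous dependence for all smooth data satisfying the necessary compatibility conditions. No symmetry, analyticity or smallness is assumed. The two sides of the shell may have different geometries and cosmological constants, and the spacetime may have any dimension $\ge 4$.
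\end{abstract}

\section{Introduction}

Matter concentrated on a submanifold produces a metric which is not smooth. Since the Einstein tensor is nonlinear, it is not clear in advance what the field equations mean for such a metric. Geroch and Traschen \cite{GT87} singled out a class of metrics whose curvature is a distribution, and showed that it admits concentrated sources only in codimension one. Thinner sources call for a nonlinear theory of distributions. Nigsch \cite{Nig19} has built such a theory and shown that the curvature of a cone is the same delta distribution for all admissible regularizations. In both settings the metric is given and its source is computed. The field equations are meant to be used in the opposite direction, and for a source which is free to move this means solving an initial value problem.

In this article we will solve this problem for thin shells, that is, for
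\begin{equation}\label{eq.einstein}
G(g) + \Lambda g = S\,\delta_\Sigma .
\end{equation}
Here $\Sigma$ is an unknown timelike hypersurface with induced metric $\gamma$, and $\Lambda$ takes constant values $\Lambda^\pm$ on its two sides. The shell is either a \emph{domain wall}, $S=-\sigma\gamma$ with $\sigma>0$, or a \emph{barotropic fluid under tension} whose waves travel more slowly than light. Our main result (Theorem \ref{thm.main}) is that every smooth initial data set with a compact shell which satisfies the necessary compatibility conditions has a development, that this development is locally unique up to isometry, and that it depends continuously on the data. Shells of dust or with positive pressure are not covered; see Remark \ref{rem.limits}.

Equation \eqref{eq.einstein} has been in constant use since Israel's work \cite{Isr66}, for instance for vacuum bubbles and branes. To our knowledge, its well-posedness has so far been established only under a symmetry assumption. In spherical symmetry it reduces to ordinary differential equations \cite{Isr66,IS84,BGG87}; see \cite{Smi26} for recent work on shells forming in spherical dust collapse. If the spacetime is invariant under reflection in a domain wall, the wall is an umbilic boundary, and Fournodavlos and Smulevici \cite{FS21,FS23} proved well-posedness in this case. This is the closest earlier result. The reflection suppresses the transverse motion of the wall, which is the main difficulty in general. Related problems which have been solved concern membranes in a given background \cite{Mil08}, null shells \cite{LR20}, and bodies whose density has a bounded jump \cite{AOS16}. The theory of the initial boundary value problem \cite{FN99,KRSW09,AA25} needs prescribed boundary data, whereas both fundamental forms of a shell are unknown.

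The difficulty is that gravitational waves which graze the shell have poor traces on it, and these traces drive its displacement $X$. In the fluid case we use that the waves of the shell are characteristic only where the surrounding wave equation is elliptic. For a domain wall the two characteristic sets touch. There we find a linear gauge, with a prescribed \emph{discontinuity} of the perturbed metric, in which $X$ couples at top order to a single component of the metric. This coupling has a positive energy because $\sigma>0$ and the dimension is at least four. The gauge is chosen anew at each step of a Nash--Moser iteration.

Several ingredients are borrowed. Subtracting the displacement from the perturbed metric is Alinhac's device \cite{Ali89}. An and Anderson \cite{AA25} treat the Dirichlet problem for the vacuum equations by a Nash--Moser argument in which the Gauss equation yields a wave equation on the boundary; their signature condition on the Brown--York tensor corresponds to our tension condition. Handling differential identities through quadratic errors goes back to Hamilton \cite{Ham77}, and our iteration is modelled on \cite{Sai89}.

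The article is organized as follows. Section \ref{sec.prelim} fixes the geometric setting and the function spaces. In Section \ref{sec.trans} we solve three linear transmission problems, and in Section \ref{sec.lin} we reduce the linearized shell equations to them. Section \ref{sec.iter} contains the iteration. The main theorem is stated and proved in Section \ref{sec.cauchy}.

\section{Preliminaries}\label{sec.prelim}

Spacetime has dimension $d+1$ with $d\ge3$ and signature $(-,+,\dots,+)$. \emph{Smooth} means smooth up to the boundary, including corners. A field is \emph{flat} at a set if it vanishes there to infinite order. The symbol $\ell(\dots)$ stands for an expression which is linear in its arguments and does not differentiate them. Its coefficients are smooth functions of the point and of finitely many derivatives of the background fields.

\subsection{Differential geometry}

For a symmetric two-tensor $h$ and a one-form $c$ we set
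\[ \hat h = h-\tfrac12(\tr h)g,\qquad \sC h=\dv\hat h,\qquad (\sB c)_{\alpha\beta}=\nabla_{(\alpha}c_{\beta)}-\tfrac12(\dv c)g_{\alpha\beta}. \]
With $\cE(g)=G(g)+\Lambda g$ one has the standard identities (cf.\ \cite{Cho09})
\begin{gather}
\ud\cE(g)h=\sW h+\sB\sC h,\qquad \sW h=-\tfrac12\Box\hat h+\ell(h),\label{eq.linE}\\
2\dv\sB c=\Box c+\Ric\cdot c,\qquad \sC\,\Lie_Yg=\Box Y+\Ric\cdot Y,\label{eq.gauge}
\end{gather}
where $\Lie$ is the Lie derivative.

Let $\Sigma$ be a timelike hypersurface with unit normal $\nu$, induced metric $\gamma$ and connection $D$. We write $K=\frac12\Lie_\nu g|_{T\Sigma}$ and $\pi=K-(\tr K)\gamma$. For a symmetric tensor $S$ on $\Sigma$ we put $\check S=S-\frac{\tr S}{d-1}\gamma$, so that $\check\pi=K$. Latin indices are tangential, an index $\nu$ denotes contraction with the normal, and $\nu h_{ab}$ is the normal derivative of a component. The Gauss and Codazzi equations read
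\begin{equation}\label{eq.GC}
G_{\nu\nu}=-\tfrac12(\pi\cdot K+R_\gamma),\qquad G_{\nu a}=D^b\pi_{ab},
\end{equation}
and along $\Sigma$ we have
\begin{gather}
(\sC h)_a=\nu h_{\nu a}+D^b\hat h_{ab}+\ell(h),\label{eq.Ca}\\
(\sC h)_\nu=\tfrac12\nu h_{\nu\nu}-\tfrac12\gamma^{ab}\nu h_{ab}+D^ah_{\nu a}+\ell(h),\label{eq.Cn}\\
2(\sB c)_{\nu a}=\nu c_a+D_ac_\nu+\ell(c),\qquad 2(\sB c)_{\nu\nu}=\nu c_\nu-D^ac_a+\ell(c).\label{eq.B}
\end{gather}
If $g$ is varied in the direction $h+\Lie_Vg$, where $V=X\nu$ on $\Sigma$, then
\begin{equation}\label{eq.var}
\begin{aligned}
\dot\gamma_{ab}&=h_{ab}+2XK_{ab},\\
\dot K_{ab}&=-D_aD_bX+\tfrac12\nu h_{ab}-D_{(a}h_{b)\nu}+\ell(h,X).
\end{aligned}
\end{equation}

\subsection{Thin shells}

Let $N^+$ and $N^-$ be $d$-dimensional manifolds with the same compact boundary $\Gamma$. Let $M^\pm$ be neighborhoods of $\{0\}\times N^\pm$ in $[0,\infty)\times N^\pm$ with common lateral boundary $\Sigma\subseteq[0,\infty)\times\Gamma$. We identify $\Gamma$ with the corner $\{0\}\times\Gamma$. The normals $\nu^\pm$ point from $M^-$ to $M^+$. For a quantity $A$ given on both sides we write $[A]=A^+-A^-$ and $\overline A=\frac12(A^++A^-)$. Jumps of tensors refer to their normal and tangential components.

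\begin{definition}\label{def.matter}
We consider two kinds of matter on $\Sigma$.
\begin{itemize}
\item[(W)] A \emph{domain wall} has $S=-\sigma\gamma$ with a constant $\sigma>0$.
\item[(F)] A \emph{fluid under tension} has $S=(\rho+p)\,\sv\otimes\sv+p\gamma$, where $\sv$ is a future unit timelike vector field and $p=p(\rho)$ is smooth on an open interval on which
\[ 0<-p<\rho,\qquad 0<p'<1. \]
We use the vector field $\psi=\rho\sv$ as unknown and set $\sigma=0$.
\end{itemize}
\end{definition}

An example of (F) is a wall of tension $\sigma_0$ carrying radiation, where $p=-\sigma_0+(\rho-\sigma_0)/(d-1)$ and $\sigma_0<\rho<d\sigma_0$. In case (W), $\psi$ and its variations are to be omitted from all formulas.

\begin{lemma}\label{lem.sub}
In case \textup{(F)} the following holds.
\begin{enumerate}
\item The form $S^{ab}\xi_a\xi_b$ has signature $(+,-,\dots,-)$ and is positive for all causal covectors $\xi\ne0$.
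\item Up to an invertible matrix factor, the linearization of $\dv S$ with respect to $\psi$ has principal part $A^aD_a$, where $A^a\xi_a$ is symmetric, and is definite for all causal $\xi\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi^\perp$ be the part of $\xi$ orthogonal to $\sv$. Then $S^{ab}\xi_a\xi_b=\rho\,\xi(\sv)^2+p|\xi^\perp|^2$, which gives (i). The components of $\dv S$ are $\sv(\rho)+(\rho+p)\dv\sv$ and $(\rho+p)D_\sv\sv+p'D^\perp\rho$. After the first is multiplied by $p'/(\rho+p)$, the symbol is the quadratic form
\[ \xi(\sv)\Bigl(\frac{p'}{\rho+p}\dot\rho^2+(\rho+p)|\dot\sv|^2\Bigr)+2p'\dot\rho\,\xi(\dot\sv),\qquad\dot\sv\perp\sv. \]
It is definite if $\xi(\sv)^2>p'|\xi^\perp|^2$.
\end{proof}

\begin{definition}
A \emph{configuration} $u=(g^+,g^-,\psi)$ consists of smooth Lorentzian metrics $g^\pm$ on $M^\pm$, for which $\{0\}\times N^\pm$ is spacelike, $\Sigma$ is timelike and $[\gamma]=0$, together with a smooth matter field $\psi$. Its \emph{residual} is $F(u)=(\cE,\cJ,\cN,\cT)$, where
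\[ \cE=G(g^\pm)+\Lambda^\pm g^\pm,\quad \cJ=[\pi]+S,\quad \cN=S\cdot\overline K+[\Lambda],\quad \cT=\dv S. \]
We call $u$ a \emph{solution} if $F(u)=0$.
\end{definition}

\begin{lemma}\label{lem.bianchi}
Every configuration satisfies
\begin{equation}\label{eq.bianchi}
\dv\cE=0,\qquad [\cE_{\nu\nu}]=\cN-\cJ\cdot\overline K,\qquad [\cE_{\nu a}]=(\dv\cJ-\cT)_a.
\end{equation}
\end{lemma}

\begin{proof}
The first equation is the Bianchi identity. The others are the jumps of \eqref{eq.GC}, because $[\pi\cdot K]=2[\pi]\cdot\overline K$.
\end{proof}

Thus the equations of motion $\cN=\cT=0$ follow from $\cE=\cJ=0$, as is well known \cite{Isr66}. If we glue $M^+$ and $M^-$ in Gaussian normal coordinates of $\Sigma$, we obtain a locally Lipschitz metric. Its Einstein tensor is a distribution, and $\cE=\cJ=0$ is equivalent to \eqref{eq.einstein} \cite{Isr66,LM07}. Such a metric lies in the class of \cite{GT87}, so its curvature is also the limit of the curvatures of its mollifications; see \cite{SV09} for the comparison with Colombeau's theory.

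\subsection{Function spaces}

Near $\Gamma$ we use coordinates $(t,y,z)$ on each side, with $y\in\Gamma$ and $z\ge0$. They agree on $\Sigma=\{z=0\}$, and $t=0$ is the initial surface. We call them \emph{adapted} if $\pd_t$, $\ud t$ and $\ud(t-z)$ are timelike. To obtain such coordinates, flow along a timelike vector field tangent to $\Sigma$ and multiply $z$ by a small constant. We extend $\nu$ as the unit normal of the level sets of $z$. The set $\{0\le z\le t\}$ is called the \emph{wedge}. A past directed causal curve which starts outside the wedge never enters it.

Fix a configuration $u_0$ with adapted coordinates. We modify and extend it, without changing it near $\Gamma$ in $\{t\ge0\}$, to two copies of $\bR\times\Gamma\times[0,\infty)$. We do this so that the pointwise conditions above persist uniformly and the components are independent of $t$ for large $|t|$ and of $z$ for large $z$. (Extend slightly to $t<0$ and compose the components with retractions in $t$ and $z$.)

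By $\cF_T$ we denote the smooth fields on $\{t\le T\}$ which vanish outside the wedge. For fields on $\Sigma$ this means that they vanish for $t\le 0$. The norms $\norm\cdot_{C^k}$ are taken over $\{t\le T\}$. They satisfy the usual interpolation, product and composition estimates \cite{Ham82}, uniformly in $T$. For a field $j\in\cF_T$ on $\Sigma$ we set
\[ (\Ext j)(t,y,z)=j(t-z,y). \]
For a variation $v=(k^+,k^-,\phi)\in\cF_T$ of a configuration we set $\Pi v=(k^+-\Ext[k_{ab}],k^-,\phi)$. Then $\Pi$ is a projection, bounded in each $C^k$, onto the variations which respect $[\gamma]=0$.

We say that $u$ is \emph{near} $u_0$ if $u-u_0\in\Pi\cF_T$ and $\norm{u-u_0}_{C^m}\le\e$. Here $m$ is large and $\e$ and $T$ are small. We will increase $m$ finitely many times. Unless we say otherwise, constants do not depend on $T$ or on the choice of $u$ near $u_0$.

\begin{lemma}\label{lem.smooth}
There are linear operators $\cS_\theta$, $\theta\ge1$, on $\Pi\cF_T$ such that for $k\ge l$
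\[ \norm{\cS_\theta v}_{C^k}\le C_k\theta^{k-l}\norm v_{C^l},\qquad \norm{v-\cS_\theta v}_{C^l}\le C_k\theta^{l-k}\norm v_{C^k}. \]
\end{lemma}

\begin{proof}
Take a Schwartz function $\varrho$ supported in $[0,\infty)$ with integral one and all higher moments zero (cf.\ \cite[Chap.~VI]{Ste70}). Average $v(t-s/\theta,y,z+s'/\theta)$ against $\varrho(s)\varrho(s')$, apply standard smoothing operators on $\Gamma$ \cite{Ham82}, and then apply $\Pi$. The average involves only earlier times and larger values of $z$, so it preserves $\cF_T$. The estimates follow from Taylor's formula as usual.
\end{proof}

For $\tau\ge1$ we write $\norm f_s$ for the norm of $e^{-\tau t}f$ in the Sobolev space with weight $(\tau^2+|\xi|^2)^{s/2}$, summed over both sides. The analogous norm on $\Sigma$ is $|f|_s$. We have $\tau\norm f_s\le\norm f_{s+1}$, and the trace, lifting and interpolation inequalities hold uniformly in $\tau$. The same is true for the restriction norms on $\{t\le T\}$. We also use pseudodifferential operators on $\Sigma$ with parameter $\tau$, which are understood to act on $e^{-\tau t}f$. For their calculus, for G\aa rding's inequality, and for the standard theory of hyperbolic Cauchy and Dirichlet problems we refer to \cite{CP82,BS07}.

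\section{Transmission problems}\label{sec.trans}

\subsection{The model problems}

Let $u$ be near $u_0$. The unknown $U$ is a section, on both sides, of a fixed vector bundle pulled back from $\Sigma$ together with a connection. The unknowns $X$ and $\phi$ are a function and a vector field on $\Sigma$. In each problem $U$ satisfies
\begin{equation}\label{eq.bulk}
\Box U+\ell(U,\pd U)=f.
\end{equation}
Problem $(\mathrm P_0)$ has the conditions
\[ [U]=f_0,\qquad[\nu U]+\ell(U^\pm)=f_1. \]
In problem $(\mathrm P_W)$ we have $U=(w,w')$ with $w$ scalar, $\beta>0$ is a constant, and
\begin{gather*}
[U]+(\beta X,0)=f_0,\qquad[\nu U]+\ell(U^\pm,X)=f_1,\\
\Box_\gamma X-\tfrac12\overline{\nu w}+\ell(U^\pm,X)=f_2.
\end{gather*}
In problem $(\mathrm P_F)$ we put $\cP(X,\phi)=(S^{ab}D_aD_bX,A^aD_a\phi)$ as in Lemma \ref{lem.sub}, and
\begin{gather*}
[U]+\ell(X)=f_0,\qquad[\nu U]+\ell(U^\pm,X,DX,\phi)=f_1,\\
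\cP(X,\phi)+\ell(\pd U^\pm)+\ell(U^\pm,X,DX,\phi)=f_2.
\end{gather*}
We abbreviate each problem as $\cA\bU=\bff$.

\begin{theorem}\label{thm.linear}
For $\bff\in\cF_T$ each of the three problems has a unique solution $\bU\in\cF_T$, and for all $k$
\[ \norm\bU_{C^k}\le C_k\bigl(\norm\bff_{C^{k+m}}+(1+\norm{u-u_0}_{C^{k+m}})\norm\bff_{C^m}\bigr). \]
\end{theorem}

The proof occupies this section. We extend $u-u_0$ and $\bff$ beyond $t=T$ by Seeley's operator \cite{See64} and a cut-off, and we denote the collection of coefficients by $\ba$. Set $e=\frac12$ for $(\mathrm P_F)$ and $e=0$ otherwise, and
\begin{align*}
\norm\bU_{\cX^k}&=\norm U_{k+1}+|X|_{k+1+e}+|\phi|_{k+e},\\
\norm\bff_{\cY^k}&=\norm f_k+|f_0|_{k+3/2}+|f_1|_{k+1/2}+|f_2|_{k+e}.
\end{align*}
Let $\cA_0$ be the operator obtained by dropping all terms $\ell$, except for $\ell(\pd U^\pm)$ in $(\mathrm P_F)$. By the trace theorem, the maps
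\begin{equation}\label{eq.orders}
\cA\colon\cX^{k+1}\to\cY^k,\qquad \cA-\cA_0\colon\cX^k\to\cY^k
\end{equation}
are bounded uniformly in $\tau$.

We call an inverse \emph{retarded} if the solution vanishes for $t\le t_0$ whenever the data do. Our aim is a retarded inverse with
\begin{equation}\label{eq.basic}
\tau\norm\bU_{\cX^k}\lesssim\norm\bff_{\cY^k}\qquad\text{for large }\tau.
\end{equation}
In \eqref{eq.basic} and in Lemma \ref{lem.trace} below, the constant and the threshold for $\tau$ may depend on $k$ and on finitely many derivatives of $\ba$, their number depending on $k$. For $k=0$ they are therefore uniform for $u$ near $u_0$.

\subsection{Higher order estimates}

\begin{lemma}\label{lem.tame}
Suppose that $\cA$ has a retarded inverse satisfying \eqref{eq.basic} for $k=0$. Let $\bU$ be smooth on $\{t\le T\}$, where $T$ is arbitrary, and let it vanish for very negative $t$ and for large $z$. Then for $\tau\ge\tau_k$, with restriction norms,
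\[ \tau\norm\bU_{\cX^k}\le C_k\bigl(\norm{\cA\bU}_{\cY^k}+\norm\ba_{C^{k+3}}\norm\bU_{\cX^0}\bigr). \]
The numbers $\tau_k$ and $C_k$ are uniform for $u$ near $u_0$. The same holds for $\cA_0$.
\end{lemma}

\begin{proof}
Applying the retarded inverse to an extension of $\cA\bU$ shows that \eqref{eq.basic} with $k=0$ holds for the restriction norms. Let $Z$ range over $\pd_t$, finitely many vector fields spanning $T\Gamma$, and multiplication by $\tau$. The commutator of $\cA$ with $Z$ has the same orders as $\cA$, with coefficients differentiated at most once. Multiplication by a $C^2$ function is bounded on all components of $\cY^0$. Hence \eqref{eq.orders} and the case $k=0$ give
\[ \tau\norm{Z^k\bU}_{\cX^0}\lesssim\norm{\cA\bU}_{\cY^k}+\sum_{j=1}^{k+1}\norm\ba_{C^{j+2}}\norm\bU_{\cX^{k+1-j}}. \]
Since $g^{zz}>0$, we can solve the derivatives of \eqref{eq.bulk} for the term with the most $z$-derivatives. By induction on their number, and because $\tau\norm f_{k-1}\le\norm f_k$, the same right hand side bounds $\tau\norm\bU_{\cX^k}$. By interpolation each term of the sum is at most
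\[ C_k\bigl(\norm\ba_{C^3}\norm\bU_{\cX^k}+\norm\ba_{C^{k+3}}\norm\bU_{\cX^0}\bigr), \]
and the first summand is absorbed for $\tau\ge\tau_k$.
\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{lem.energy}
For $(\mathrm P_0)$ and $(\mathrm P_W)$, the operator $\cA_0$ has a retarded inverse satisfying \eqref{eq.basic} for all $k$.
\end{lemma}

\begin{proof}
Let $k=0$. Subtracting a section $U_0$ with the prescribed jumps and with $\norm{U_0}_2\lesssim|f_0|_{3/2}+|f_1|_{1/2}$, we may assume that $f_0=f_1=0$. We use the energy current with multiplier $e^{-2\tau t}\pd_t$. As $\pd_t$ is timelike and tangent to $\Sigma$, the divergence theorem gives, for each component $w$ of $U$ and some $c>0$,
\[ c\tau\norm w_1^2\le-\int_\Sigma e^{-2\tau t}[\nu w\,\pd_tw]+C(\norm f_0+\norm U_1)\norm U_1. \]
In $(\mathrm P_0)$, and for the components $w'$ in $(\mathrm P_W)$, the integral vanishes. For the first component in $(\mathrm P_W)$ we have $-[\nu w\,\pd_tw]=\beta\,\nu w\,\pd_tX$. The same multiplier on $\Sigma$ gives
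\[ c\tau|X|_1^2\le-\int_\Sigma e^{-2\tau t}\bigl(\tfrac12\nu w+f_2\bigr)\pd_tX+C|X|_1^2. \]
If we add $2\beta$ times this inequality, the terms containing $\nu w$ cancel. This proves the estimate, and letting $\tau\to\infty$ gives uniqueness and the support property.

For existence, let the data be smooth and compactly supported. The problem for $(w,X)$ has the weak form
\[ \int g^{-1}(\ud w,\ud\tilde w)+2\beta\int_\Sigma\gamma^{-1}(\ud X,\ud\tilde X)=-\int f\tilde w-2\beta\int_\Sigma f_2\tilde X \]
for all test pairs with $[\tilde w]=-\beta\tilde X$. We apply Galerkin's method \cite{LiM72} in the space of pairs which are $H^1$ on the time slices of both sides and of $\Sigma$ and obey this linear condition. The space does not depend on $t$, so the approximations satisfy the energy estimate above. Differentiating their equations in $t$ bounds all time derivatives in the same way. The spatial part of the form is coercive because $\pd_t$ is timelike and $\beta>0$. Difference quotients along $\Gamma$, which preserve the space, therefore give tangential regularity on each slice, and \eqref{eq.bulk} gives regularity in $z$. The remaining components are treated in the same way without $X$.

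For $k>0$ we apply Lemma \ref{lem.tame}, let $T\to\infty$, and absorb the last term by means of $\norm\bU_{\cX^0}\le\tau^{-k}\norm\bU_{\cX^k}$. The inverse extends to $\cY^k$ by density.
\end{proof}

\subsection{Traces in the elliptic region}

We now turn to $(\mathrm P_F)$. By Lemma \ref{lem.sub}, $\cP$ is hyperbolic with respect to $\ud t$ and its real characteristic covectors are uniformly spacelike. Hence there are $c_0>0$ and an operator $\chi$ of order zero with parameter, the same for all $u$ near $u_0$, with two properties. Its symbol is supported in
\begin{equation}\label{eq.ell}
\gamma^{-1}(\xi,\xi)\ge c_0(|\xi|^2+\tau^2),
\end{equation}
and the principal symbol of $\cP$ at $\xi-i\tau\,\ud t$, $\tau\ge0$, is invertible on the support of the symbol of $1-\chi$.

\begin{lemma}\label{lem.trace}
Let $U$ be the solution of $\Box U=f$, $[U]=f_0$, $[\nu U]=f_1$, and put $n_k=\norm f_k+|f_0|_{k+3/2}+|f_1|_{k+1/2}$. Then for large $\tau$
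\[ |\pd U^\pm|_{k-1/2}\lesssim\tau^{-1}n_k,\qquad|\chi\,\pd U^\pm|_{k+1/2}\lesssim n_k. \]
\end{lemma}

\begin{proof}
By density we may take smooth data. A section $U_0$ with $\norm{U_0}_{k+2}\lesssim n_k$ satisfies both estimates, so we may also assume that $f_0=f_1=0$. In this proof we absorb the factor $e^{-\tau t}$ into $U$ and $f$. With $L=(\tau^2-\pd_t^2-\Delta_\Gamma)^{1/2}$ we have the trace inequality
\begin{equation}\label{eq.tr}
|\omega|_s\lesssim\norm{L^{s+1/2}\omega}_{L^2}+\norm{L^{s-1/2}\pd_z\omega}_{L^2}.
\end{equation}
Lemma \ref{lem.energy} gives $\norm U_{k+1}\lesssim\tau^{-1}n_k$, and the equation gives the same bound for $\norm{L^{k-1}\pd_z^2U}_{L^2}$. The first estimate follows.

For the second, let $\eta(z)$ be a cut-off which equals one near $z=0$. We take its support so small that the metrics $\gamma_z$ of the level sets satisfy \eqref{eq.ell} there, with $c_0/2$, on the support of $\chi$. Put $\Theta=\eta L^{k+1}\chi$ and $\widetilde U=\Theta U$, and consider the sesquilinear form
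\[ q(U,U')=\int g^{-1}(\ud U+\tau U\,\ud t,\ \ud U'-\tau U'\,\ud t). \]
We have $q(U,U')=-\int\langle f,U'\rangle$ whenever $[U']=0$, and this applies to $U'=\Theta^*\widetilde U$. The commutators of $\Theta$ with the coefficients are tangential operators of order $k$, and those with derivatives have order $k+1$. Therefore
\[ |q(\widetilde U,\widetilde U)|\lesssim(\norm f_k+\norm U_{k+1})\norm{\widetilde U}_1. \]
On the other hand,
\[ \operatorname{Re}q(\widetilde U,\widetilde U)=\int|\nu\widetilde U|^2+\gamma_z^{-1}(\ud\widetilde U,\ud\widetilde U)-\tau^2g^{tt}|\widetilde U|^2. \]
Since $g^{tt}<0$, G\aa rding's inequality on each level set bounds this from below by $c\norm{\widetilde U}_1^2-C\norm U_{k+1}^2$. Hence $\norm{\widetilde U}_1\lesssim n_k$. Applying $\eta\chi$ to the equation, solved for $\pd_z^2U$, we also obtain $\norm{L^k\pd_z^2(\eta\chi U)}_{L^2}\lesssim n_k$, the commutators being bounded by $\norm U_{k+1}$. Now \eqref{eq.tr} with $s=k+\frac12$ gives the claim.
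\end{proof}

\begin{lemma}\label{lem.fluid}
For $(\mathrm P_F)$, the operator $\cA_0$ has a retarded inverse satisfying \eqref{eq.basic} for all $k$.
\end{lemma}

\begin{proof}
The system is triangular. We first find $U$ by Lemma \ref{lem.energy} and then solve $\cP(X,\phi)=r$ with $r=f_2-\ell(\pd U^\pm)$. The hyperbolic estimate for $\cP$ reads
\[ \tau\bigl(|X|_{k+3/2}+|\phi|_{k+1/2}\bigr)\lesssim|\cP(X,\phi)|_{k+1/2}. \]
By the choice of $\chi$ there is an operator $Q$, of order $-2$ in the first component and $-1$ in the second, with $\cP Q=1-\chi+R$ and $R$ of order $-1$. For any $r'$ we have $\cP^{-1}r'=Qr'+\cP^{-1}(\chi r'-Rr')$. Using this for $r'=\ell(\pd U^\pm)$, we get
\[ |X|_{k+3/2}+|\phi|_{k+1/2}\lesssim\tau^{-1}|f_2|_{k+1/2}+|\pd U^\pm|_{k-1/2}+\tau^{-1}|\chi\,\pd U^\pm|_{k+1/2}. \]
By Lemma \ref{lem.trace} the right hand side is $\lesssim\tau^{-1}\norm\bff_{\cY^k}$.
\end{proof}

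\begin{proof}[Proof of Theorem \ref{thm.linear}]
By \eqref{eq.orders} and Lemmas \ref{lem.energy} and \ref{lem.fluid}, the operator $\cA_0^{-1}(\cA-\cA_0)$ has norm $O(\tau^{-1})$ on $\cX^k$. The Neumann series therefore gives an inverse of $\cA$ satisfying \eqref{eq.basic}. Its terms are retarded and do not depend on $k$ or $\tau$, so the solution is smooth and vanishes for $t\le0$. It vanishes outside the wedge by the domain of dependence property of \eqref{eq.bulk}.

Now apply Lemma \ref{lem.tame} with the fixed value $\tau=\tau_k$, and estimate $\norm\bU_{\cX^0}$ by the case $k=0$. This gives uniqueness. Together with Sobolev's embedding and the composition estimate for $\ba$, it also gives the stated inequality.
\end{proof}

\section{The linearized shell equations}\label{sec.lin}

Let $u$ be near $u_0$. Given symmetric tensors $h=h^\pm$, a function $X$ and a vector field $\phi$ in $\cF_T$, we put $V=(\Ext X)\nu$ on both sides. A dot denotes the derivative at $u$ in the direction $(h+\Lie_Vg,\phi)$. This direction need not respect $[\gamma]=0$, so we agree that $S$, $\cN$ and $\cT$ are formed with $\gamma^-$. Set
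\[ \beta=\frac{2(d-2)}{d-1}\,\sigma. \]
We consider the system
\begin{gather}
\sW h=r_1,\label{eq.L1}\\
[h_{ab}]=2X\check S_{ab},\qquad[h_{\nu a}]=0,\qquad[h_{\nu\nu}]=-\beta X,\label{eq.L2}\\
\dot\cJ=r_2,\qquad[\sC h]=0,\label{eq.L3}\\
\dot\cN-\sigma\,\overline{(\sC h)_\nu}=r_3,\qquad\dot\cT=r_4.\label{eq.L4}
\end{gather}
The last equation is absent in case (W). The first condition in \eqref{eq.L2} expresses that the two induced metrics remain equal, while the other two are our choice of gauge.

\begin{proposition}\label{prop.reduce}
The system \eqref{eq.L1}--\eqref{eq.L4} is equivalent to a problem of the form $(\mathrm P_W)$ in case \textup{(W)} and of the form $(\mathrm P_F)$ in case \textup{(F)}, with $\bff=\ell(r_1,\dots,r_4)$.
\end{proposition}

\begin{proof}
We take as unknown $U=(w,w')$ with $w=h_{\nu\nu}$ and $w'=(\hat h_{ab},h_{\nu a})$. Since
\[ \hat h_{ab}=h_{ab}-\tfrac12(\gamma^{cd}h_{cd}+h_{\nu\nu})\gamma_{ab} \]
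and $d\ne2$, the map $h\mapsto U$ is invertible. By \eqref{eq.linE}, equation \eqref{eq.L1} has the form \eqref{eq.bulk}, and \eqref{eq.L2} has the form $[U]+\ell(X)=0$. In case (W) we have $\check S=\frac\sigma{d-1}\gamma$, and hence
\begin{equation}\label{eq.key}
[\hat h_{ab}]=\Bigl(\frac{2\sigma}{d-1}-\frac{d\sigma}{d-1}+\frac\beta2\Bigr)X\gamma_{ab}=0.
\end{equation}
In this case \eqref{eq.L2} thus says that $[U]+(\beta X,0)=0$, with $\beta>0$.

Assume \eqref{eq.L2}. In the jump of $\dot K$ given by \eqref{eq.var} the terms $D_aD_bX$ cancel, and so do the terms $D_{(a}h_{b)\nu}$. Thus $\dot\cJ=r_2$ is equivalent to $[\nu h_{ab}]=2\check r_2+\ell(h^\pm,X,\phi)$. By \eqref{eq.Ca} and \eqref{eq.Cn}, the equation $[\sC h]=0$ is equivalent to
\[ [\nu h_{\nu a}]=-D^b[\hat h_{ab}]+\ell(h^\pm),\qquad[\nu h_{\nu\nu}]=\gamma^{ab}[\nu h_{ab}]+\ell(h^\pm). \]
The term $D^b[\hat h_{ab}]$ is of the form $\ell(X,DX)$, and in case (W) it vanishes by \eqref{eq.key}. So \eqref{eq.L3} is the required condition on $[\nu U]$.

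In case (W) we have $\cN=-\sigma\tr\overline K+[\Lambda]$. In the sum of \eqref{eq.Cn} and the trace of \eqref{eq.var}, the terms $\gamma^{ab}\nu h_{ab}$ and $D^ah_{\nu a}$ cancel. This leaves
\[ \dot\cN-\sigma\,\overline{(\sC h)_\nu}=\sigma\bigl(\Box_\gamma X-\tfrac12\overline{\nu w}\bigr)+\ell(h^\pm,X). \]
In case (F), \eqref{eq.var} gives $\dot\cN=-S^{ab}D_aD_bX+\ell(\pd h^\pm,h^\pm,X,\phi)$. Finally, $\dot\cT$ is of first order in $\dot\gamma$ and $\phi$. Up to an invertible factor it therefore equals $A^aD_a\phi+\ell(\pd h^-,h^-,X,DX,\phi)$.
\end{proof}

For the rest of this section and in the next one we assume that $F(u_0)$, extended by zero to $t<0$, agrees near $\Gamma$ with an element of $\cF_T$. For small $T$ we may then regard $F(u)$ as an element of $\cF_T$ for every $u$ near $u_0$. Because of \eqref{eq.bianchi}, the operator $\ud F(u)$ is not surjective. It is enough, however, to invert it on the residual itself, up to a quadratic error.

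\begin{proposition}\label{prop.newton}
For every $u$ near $u_0$ there is $v=v(u)\in\Pi\cF_T$ such that
\begin{gather}
\norm v_{C^k}+\norm{F(u)}_{C^k}\le C_k(1+\norm{u-u_0}_{C^{k+m}})\qquad\text{for all }k,\label{eq.N1}\\
\norm v_{C^0}\le C\norm{F(u)}_{C^m},\label{eq.N2}\\
\norm{F(u)+\ud F(u)v}_{C^0}\le C\norm{F(u)}_{C^m}^2.\label{eq.N3}
\end{gather}
\end{proposition}

\begin{proof}
We solve \eqref{eq.L1}--\eqref{eq.L4} with $(r_1,\dots,r_4)=-F(u)$ and put $v=\Pi(h+\Lie_Vg,\phi)$. Then \eqref{eq.N1} and \eqref{eq.N2} follow from Theorem \ref{thm.linear} and the product and composition estimates.

We write $A\approx B$ if, for each fixed $k$, $\norm{A-B}_{C^k}\le C\norm{F(u)}^2_{C^m}$ holds once $m$ is large enough. Only finitely many values of $k$ will be needed. By Theorem \ref{thm.linear}, every differential expression which is bilinear in $F(u)$ and $(h,X,\phi)$ is $\approx0$.

Since $[K]+\check S=\check\cJ$, \eqref{eq.var} and \eqref{eq.L2} give $[\dot\gamma]=2X\check\cJ\approx0$. Hence $v\approx(h+\Lie_Vg,\phi)$. Moreover, $\ud\cE(g)\Lie_Vg=\Lie_V\cE\approx0$. With $c=\sC h$, the components of $F'=F(u)+\ud F(u)v$ therefore satisfy
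\begin{equation}\label{eq.Fprime}
\cE'\approx\sB c,\qquad\cJ'\approx0,\qquad\cN'\approx\sigma\overline{c_\nu},\qquad\cT'\approx0.
\end{equation}
It remains to show that $c\approx0$.

The identities \eqref{eq.bianchi} have the form $\mathcal B_uF(u)=0$, where $\mathcal B_u$ is a linear differential operator with coefficients depending on $u$. They hold for $u+sv$ with small $s$, because $\Pi v=v$. Differentiating at $s=0$ gives $\mathcal B_u\,\ud F(u)v\approx0$, and so $\mathcal B_uF'\approx0$. By \eqref{eq.Fprime} this means
\[ \dv\sB c\approx0,\qquad[(\sB c)_{\nu\nu}]\approx\sigma\overline{c_\nu},\qquad[(\sB c)_{\nu a}]\approx0. \]
By \eqref{eq.L3} we have $[c]=0$, so the tangential derivatives in \eqref{eq.B} have no jump. Together with \eqref{eq.gauge} we obtain
\[ \Box c+\Ric\cdot c\approx0,\qquad[c]=0,\qquad[\nu c]+\ell(c^\pm)\approx0. \]
This is problem $(\mathrm P_0)$, and Theorem \ref{thm.linear} gives $c\approx0$.
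\end{proof}

\section{The iteration}\label{sec.iter}

\begin{theorem}\label{thm.iter}
Under the above assumption on $F(u_0)$, for small $T>0$ there is $u\in u_0+\Pi\cF_T$ with $F(u)=0$.
\end{theorem}

\begin{proof}
Let $\theta_0\ge2$ and $\theta_{j+1}=\theta_j^{5/4}$, and define
\[ v_j=v(u_j),\qquad u_{j+1}=u_j+\cS_{\theta_j}v_j. \]
We claim that, for $\theta_0$ large and $T$ small, each $u_j$ is near $u_0$ and $\norm{F(u_j)}_{C^0}\le\theta_j^{-4}$. The constants below do not depend on $j$, $\theta_0$ or $T$. We may therefore fix $\theta_0$ first and then choose $T$ so that the claim holds for $j=0$. This is possible since $F(u_0)$ vanishes at $t=0$.

Suppose that the claim holds for all $i\le j$. For $k\ge m$ put $M_i=1+\norm{u_i-u_0}_{C^k}$. Lemma \ref{lem.smooth} and \eqref{eq.N1} give $M_{i+1}\le C_k\theta_i^mM_i$. Since $\theta_0\cdots\theta_{i-1}\le\theta_i^4$ and $C_k^i\le C_k'\theta_i$, it follows that
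\[ \norm{v_i}_{C^k}+\norm{F(u_i)}_{C^k}\le C_k\theta_i^{4m+1}\qquad\text{for all }k. \]
The exponent does not depend on $k$. Interpolating with a sufficiently high norm, we get $\norm{F(u_i)}_{C^m}\le C\theta_i^{-7/2}$. By \eqref{eq.N2} the same bound holds for $\norm{v_i}_{C^0}$, and a second interpolation gives
\begin{equation}\label{eq.decay}
\norm{v_i}_{C^k}\le C_k\theta_i^{-3}\qquad\text{for all }k.
\end{equation}
Hence $\norm{u_{j+1}-u_0}_{C^m}\le C\sum_i\theta_i^{-3}\le\e$ if $\theta_0$ is large. As $F$ is a differential operator of order two, Taylor's formula, \eqref{eq.N3} and Lemma \ref{lem.smooth} yield
\[ \norm{F(u_{j+1})}_{C^0}\lesssim\norm{F(u_j)}_{C^m}^2+\theta_j^{-3}\norm{v_j}_{C^5}+\norm{v_j}_{C^2}^2\lesssim\theta_j^{-6}. \]
For large $\theta_0$ this is at most $\theta_j^{-5}=\theta_{j+1}^{-4}$, which proves the claim. By \eqref{eq.decay} the sequence $u_j$ converges in every $C^k$, and its limit satisfies $F(u)=0$.
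\end{proof}

\section{The Cauchy problem}\label{sec.cauchy}

\begin{definition}\label{def.data}
The \emph{initial data} induced by a configuration consist of
\begin{enumerate}
\item the first and second fundamental forms of $\{0\}\times N^\pm$;
\item the functions $g^\pm(n^\pm,\nu^\pm)$ on $\Gamma$, where $n^\pm$ are the future unit normals of the initial surfaces;
\item in case (F), the values on $\Gamma$ of $\rho$ and of the component of $\sv$ tangent to $\Gamma$.
\end{enumerate}
Data are \emph{compatible} if they satisfy the vacuum constraint equations with cosmological constant $\Lambda^\pm$ on $N^\pm$ and are induced by some configuration whose residual is flat at $\Gamma$. A \emph{development} is a solution which induces the data.
\end{definition}

The functions in (ii) describe the initial normal velocity of the shell. Compatibility is clearly necessary for the existence of a development. Apart from the constraint equations, it only involves the Taylor series of the data at $\Gamma$. We can now state the main result.

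\begin{theorem}\label{thm.main}
Let $d\ge3$ and $\Lambda^\pm\in\bR$, let $\Gamma$ be compact, and let the shell be a domain wall or a fluid under tension.
\begin{enumerate}
\item Every smooth compatible initial data set has a smooth development.
\item Any two developments of the same data are isometric near the initial surface. More precisely, there are diffeomorphisms $\Phi^\pm$ between neighborhoods of $\{0\}\times N^\pm$ in $M^\pm$ which fix the initial surfaces, agree on $\Sigma$, and pull back one development to the other.
\item If a sequence of compatible data sets converges in $C^\infty$ to a compatible data set, then suitable developments are defined on a common neighborhood of $\Gamma$ and converge there in $C^\infty$.
\end{enumerate}
\end{theorem}

Away from $\Gamma$ these statements are classical \cite{CG69,Cho09}. We first use the classical theory to confine the problem to the wedge.

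\begin{lemma}\label{lem.corner}\leavevmode
\begin{enumerate}
\item Compatible data are induced by a configuration $u_0$ whose residual is flat at $\Gamma$ and vanishes outside the wedge. For a convergent sequence of data, these configurations can be chosen to converge in $C^\infty$ near $\Gamma$.
\item If $u$ and $u'$ are developments of the same data, then $u'-u\in\Pi\cF_T$ for small $T$, after $u'$ has been pulled back by diffeomorphisms as in Theorem \ref{thm.main}\,\textup{(ii)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Extend the data on each side smoothly across $\Gamma$ and solve the reduced Einstein equations in wave gauge. The resulting metrics depend continuously on the data and satisfy $\cE=0$ in the domain of dependence of $N^\pm$. In particular, $\cE$ is flat at $\Gamma$. In Gaussian normal coordinates of the initial surface, the Einstein equations can be solved for the second time derivatives of the metric. In these coordinates our metrics thus have the same Taylor series at $\Gamma$ as those of the configuration in Definition \ref{def.data}.

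Seen from either side, the shell of that configuration satisfies
\begin{equation}\label{eq.oneside}
S\cdot K^\pm=-[\Lambda]\mp\tfrac12S\cdot\check S,\qquad\dv S=0
\end{equation}
to infinite order at $\Gamma$. Write it as a graph. Since $S^{tt}\neq0$ and $A^t$ is invertible, \eqref{eq.oneside} can be solved for the second time derivative of the graph function and then for the first time derivative of $\psi$. The data fix the tangent spaces of the shell and the value of $\psi$ along $\Gamma$. Hence they determine all Taylor coefficients of the shell and of $\psi$, and each coefficient depends continuously on them.

We realize these series by Borel's lemma, using the same cut-offs along a convergent sequence. We identify the two hypersurfaces so obtained by means of Gaussian normal coordinates of $\Gamma$ in them, and take $\psi$ from one side. Up to a change of coordinates, the result has the same Taylor series at $\Gamma$ as the given configuration. Thus $[\gamma]$ and the residual are flat at $\Gamma$. Finally we pass to adapted coordinates and subtract $\Ext[\gamma]$ from $g^+$. This changes the metric only in the wedge, and the complement of the wedge lies in the domain of dependence.

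(ii) Extend the metrics smoothly across $\Sigma$, and let $\Phi^\pm$ match the Gaussian normal coordinates of the initial surfaces. By classical uniqueness, $\Phi^\pm$ is an isometry outside the wedge for small $t$, if $z$ is scaled suitably for both metrics. By the argument in (i), $\Phi^\pm|_\Sigma$ agrees to infinite order at $\Gamma$ with the map $\varphi\colon\Sigma\to\Sigma$ which matches the Gaussian normal coordinates of $\Gamma$ for $\gamma$ and $\gamma'$. Moreover, $\varphi^*\psi'-\psi$ is flat at $\Gamma$. It suffices to add to $\Phi^\pm$ the extension $\Ext$ of the flat difference between $\varphi$ and $\Phi^\pm|_\Sigma$, written in a fixed tubular neighborhood of the diagonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Part (i) follows from Lemma \ref{lem.corner}\,(i) and Theorem \ref{thm.iter}. The solution differs from $u_0$ only in the wedge and by terms which are flat at $\Gamma$, so it induces the given data.

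For (iii) we take a convergent sequence of configurations $u_0$. All constants, and hence $\theta_0$ and $T$, can be chosen uniformly along a tail of the sequence. The difference of two solutions of the linear problem solves one of the two problems with small data. By Theorem \ref{thm.linear}, $v(u)$ thus depends continuously on $u$ in $C^\infty$, and so each iterate $u_j$ converges along the sequence. By \eqref{eq.decay} the iterates converge to the solutions uniformly along the sequence, which gives (iii).

It remains to prove (ii). By Lemma \ref{lem.corner}\,(ii) we may assume that $u'-u\in\Pi\cF_T$, and we take $u_0=u$. Let $\varphi$ be the wave map from $(\Sigma,\gamma)$ to $(\Sigma,\gamma')$ which is the identity for $t\le0$. Let $\Phi^\pm$ be the wave maps from $g^\pm$ to $g'^\pm$ which have Dirichlet data $\varphi$ and are the identity for $t\le0$. These are semilinear wave equations whose sources vanish in the past, so they have smooth solutions for a short time. The maps $\Phi^\pm$ are diffeomorphisms there and equal the identity outside the wedge. We replace $u'$ by its pullback and write $\delta=u'-u=(k^+,k^-,\psi'-\psi)\in\Pi\cF_T$. The identity maps are now wave maps, which says precisely that
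\begin{equation}\label{eq.wavegauge}
\sC k=0,\qquad\sC_\gamma(k|_{T\Sigma})=0,
\end{equation}
where $\sC_\gamma$ is the operator $\sC$ of $(\Sigma,\gamma)$.

We use $\approx$ as before, with $\norm\delta_{C^m}^2$ in place of $\norm{F(u)}_{C^m}^2$. Since both configurations are solutions, $\ud F(u)\delta\approx0$. We look for vector fields $Y=Y^\pm\in\cF_T$ with
\[ \Box Y+\Ric\cdot Y=0,\qquad[Y]=0, \]
such that $h=k-\Lie_Yg$ and $X=Y_\nu|_\Sigma$ satisfy $[h_{\nu a}]=0$ and $[h_{\nu\nu}]=-\beta X$. We have
\[ (\Lie_Yg)_{\nu a}=\nu Y_a+D_aY_\nu+\ell(Y),\qquad(\Lie_Yg)_{\nu\nu}=2\nu Y_\nu+\ell(Y). \]
So this is a problem of the form $(\mathrm P_0)$, and $Y$ exists. By \eqref{eq.gauge} and \eqref{eq.wavegauge}, $\sC h=0$.

Write $Y=V+Y'$ with $V=(\Ext X)\nu$. Then $Y'$ is tangent to $\Sigma$ and has the same value there on both sides. By covariance, $\ud F(u)\Lie_{Y'}u=\Lie_{Y'}F(u)=0$. With $\phi=\psi'-\psi-\Lie_{Y'}\psi$ we have
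\[ \delta=(h+\Lie_Vg,\phi)+\Lie_{Y'}u. \]
From $[k_{ab}]=0$ and $[K]=-\check S$ we obtain $[h_{ab}]=2X\check S_{ab}$. Hence $(h,X,\phi)$ solves \eqref{eq.L1}--\eqref{eq.L4} with right hand side $\ud F(u)\delta$. By Proposition \ref{prop.reduce} and Theorem \ref{thm.linear}, $(h,X,\phi)\approx0$.

It follows that $k|_{T\Sigma}\approx\Lie_{Y'}\gamma$. The second equation in \eqref{eq.wavegauge} then gives $\Box_\gamma Y'+\Ric_\gamma\cdot Y'\approx0$ on $\Sigma$, so that $Y|_\Sigma\approx0$. The estimate for the Dirichlet problem on each side now gives $Y\approx0$. Altogether $\delta\approx0$, and by interpolation
\[ \norm\delta_{C^0}\le C\norm\delta_{C^m}^2\le C\norm\delta_{C^0}\norm\delta_{C^{2m}}. \]
The constants do not depend on $T$. As $\delta$ is smooth and vanishes for $t\le0$, we have $\norm\delta_{C^{2m}}\to0$ as $T\to0$. Thus $\delta=0$ for small $T$. This completes the proof of Theorem \ref{thm.main}.
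\end{proof}

\begin{remark}
There are many compatible data which are neither symmetric nor analytic. For $d=3$, start from a spherical shell of radius $R$ with flat interior and Schwarzschild exterior at a moment of time symmetry \cite{Isr66,IS84}. Replace the exterior spatial metric by $f^2\,\ud r^2+s_r$, where $s_r$ is any family of metrics on $S^2$ which agrees with the round one to infinite order at $r=R$. As in Bartnik's construction \cite{Bar93}, the constraint is a forward parabolic equation for $f$ near $r=R$. Its solution with the Schwarzschild initial value agrees with the Schwarzschild coefficient to infinite order at $r=R$. The new data are therefore compatible, and their asymmetry may reach up to the shell.
\end{remark}

\begin{remark}\label{rem.limits}
The condition $p<0$ is exactly what makes the operator $S^{ab}D_aD_b$ governing the displacement a wave operator. For $p>0$ it is elliptic and for dust it degenerates. One expects ill-posedness in these cases (see \cite{YBP23} for a linear stability analysis), but we do not prove this. The iteration loses derivatives, and we make no claim about the optimal regularity of the data.
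\end{remark}

\begin{thebibliography}{KRSW09}

\bibitem[AA25]{AA25} Z.~An and M.~T. Anderson. Well-posed geometric boundary data in general relativity: Dirichlet boundary data. Preprint, 2025.

\bibitem[Ali89]{Ali89} S.~Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.

\bibitem[AOS16]{AOS16} L.~Andersson, T.~A. Oliynyk and B.~G. Schmidt. Dynamical compact elastic bodies in general relativity. \emph{Arch. Ration. Mech. Anal.} 220 (2016), 849--887.

\bibitem[Bar93]{Bar93} R.~Bartnik. Quasi-spherical metrics and prescribed scalar curvature. \emph{J. Differential Geom.} 37 (1993), 31--71.

\bibitem[BGG87]{BGG87} S.~K. Blau, E.~I. Guendelman and A.~H. Guth. Dynamics of false-vacuum bubbles. \emph{Phys. Rev. D} 35 (1987), 1747--1766.

\bibitem[BS07]{BS07} S.~Benzoni-Gavage and D.~Serre. \emph{Multidimensional Hyperbolic Partial Differential Equations}. Oxford University Press, 2007.

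\bibitem[CG69]{CG69} Y.~Choquet-Bruhat and R.~Geroch. Global aspects of the Cauchy problem in general relativity. \emph{Comm. Math. Phys.} 14 (1969), 329--335.

\bibitem[Cho09]{Cho09} Y.~Choquet-Bruhat. \emph{General Relativity and the Einstein Equations}. Oxford University Press, 2009.

\bibitem[CP82]{CP82} J.~Chazarain and A.~Piriou. \emph{Introduction to the Theory of Linear Partial Differential Equations}. North-Holland, 1982.

\bibitem[FN99]{FN99} H.~Friedrich and G.~Nagy. The initial boundary value problem for Einstein's vacuum field equation. \emph{Comm. Math. Phys.} 201 (1999), 619--655.

\bibitem[FS21]{FS21} G.~Fournodavlos and J.~Smulevici. The initial boundary value problem for the Einstein equations with totally geodesic timelike boundary. \emph{Comm. Math. Phys.} 385 (2021), 1615--1653.

\bibitem[FS23]{FS23} G.~Fournodavlos and J.~Smulevici. The initial boundary value problem in general relativity: the umbilic case. \emph{Int. Math. Res. Not.} (2023), 3790--3807.

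\bibitem[GT87]{GT87} R.~Geroch and J.~Traschen. Strings and other distributional sources in general relativity. \emph{Phys. Rev. D} 36 (1987), 1017--1031.

\bibitem[Ham77]{Ham77} R.~S. Hamilton. Deformation of complex structures on manifolds with boundary. I. \emph{J. Differential Geom.} 12 (1977), 1--45.

\bibitem[Ham82]{Ham82} R.~S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem[IS84]{IS84} J.~Ipser and P.~Sikivie. Gravitationally repulsive domain wall. \emph{Phys. Rev. D} 30 (1984), 712--719.

\bibitem[Isr66]{Isr66} W.~Israel. Singular hypersurfaces and thin shells in general relativity. \emph{Nuovo Cimento B} 44 (1966), 1--14.

\bibitem[KRSW09]{KRSW09} H.-O. Kreiss, O.~Reula, O.~Sarbach and J.~Winicour. Boundary conditions for coupled quasilinear wave equations with application to isolated systems. \emph{Comm. Math. Phys.} 289 (2009), 1099--1129.

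\bibitem[LiM72]{LiM72} J.-L. Lions and E.~Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications I}. Springer, 1972.

\bibitem[LM07]{LM07} P.~G. LeFloch and C.~Mardare. Definition and stability of Lorentzian manifolds with distributional curvature. \emph{Port. Math.} 64 (2007), 535--573.

\bibitem[LR20]{LR20} J.~Luk and I.~Rodnianski. High-frequency limits and null dust shell solutions in general relativity. arXiv:2009.08968.

\bibitem[Mil08]{Mil08} O.~Milbredt. The Cauchy problem for membranes. PhD thesis, Freie Universit\"at Berlin, 2008.

\bibitem[Nig19]{Nig19} E.~A. Nigsch. Spacetimes with distributional semi-Riemannian metrics and their curvature. arXiv:1902.06470.

\bibitem[Sai89]{Sai89} X.~Saint Raymond. A simple Nash--Moser implicit function theorem. \emph{Enseign. Math.} 35 (1989), 217--226.

\bibitem[See64]{See64} R.~T. Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.

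\bibitem[Smi26]{Smi26} M.~Smith. Shell crossing and the dynamical formation of thin shells in the collapse of self-gravitating relativistic dust. arXiv:2611.22970.

\bibitem[Ste70]{Ste70} E.~M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem[SV09]{SV09} R.~Steinbauer and J.~A. Vickers. On the Geroch--Traschen class of metrics. \emph{Classical Quantum Gravity} 26 (2009), 065001.

\bibitem[YBP23]{YBP23} H.~Yang, B.~Bonga and Z.~Pan. Dynamical instability of self-gravitating membranes. \emph{Phys. Rev. Lett.} 130 (2023), 011402.

\end{thebibliography}

\end{document}
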